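\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}

\begin{document}
\title[Non-arithmetic Riemannian foliations]{Non-arithmetic Riemannian foliations\\ and the realization of holonomy groups}
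\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C12, 57R30, 22E40}
\keywords{Riemannian foliation, Lie foliation, holonomy, arithmetic group, deformation}

\begin{abstract}
We prove that every finitely generated subgroup of a connected semisimple Lie group $G$ is contained in the holonomy group of a Lie $G$-foliation with dense leaves on a closed manifold. The same holds for real algebraic groups. In particular, Riemannian foliations with noncompact simple structural algebra need not be arithmetic or rigid. We realize groups such as $SL_n(\Z[\sqrt2][t_1,\dots,t_m])$ exactly, and we deform arithmetic foliations into non-arithmetic ones. We also show that every germ of a real algebraic set defined over $\Z$ is the deformation space of the holonomy of a minimal Riemannian foliation of codimension two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

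Let $\mathcal F$ be a Riemannian foliation of a closed manifold. By Molino's theory \cite{Mo}, its transverse dynamics is governed by a dense subgroup $\Gamma$ of a Lie group $G$: on the transverse frame bundle, each leaf closure carries a Lie $G$-foliation with holonomy group $\Gamma$. The index theorems for basic Dirac operators of Br\"uning, Kamber and Richardson \cite{BKR} and of Gorokhovsky and Lott \cite{GL} take the transverse structure as given. To determine which groups $\Gamma$ occur is the realization problem, which goes back to Haefliger in the 1980s (see \cite{H1}, \cite{H2}, \cite{Gh}, \cite{Me2}). When $G$ is simple and noncompact, all earlier dense examples known to us come from arithmetic lattices and their commensurators, and their traces are algebraic numbers. Our main theorem (Theorem \ref{main}) shows that this is far from the general situation.

\medskip
\noindent\emph{Every finitely generated subgroup of a connected semisimple Lie group $G$ is contained in the holonomy group of a Lie $G$-foliation with dense leaves, on a closed manifold whose dimension depends only on $G$.}
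\medskip

Thus the field of traces can have arbitrarily large transcendence degree, already for $G=PSL_2(\R)$. The result extends to all Lie groups that are locally isomorphic to real algebraic groups, in particular to all perfect ones (Theorem \ref{algebraic}). The foliations come in families. For every noncompact simple $G$ we obtain a foliation with arithmetic holonomy that deforms into uncountably many inequivalent ones (Corollary \ref{deform}).

The proof starts from a \emph{nonuniform} arithmetic lattice $\Delta$ in a product $G\times G'$. We show that its locally symmetric space can be truncated transversally to the foliation given by the second factor. If $P\subset G$ is a rational minimal parabolic subgroup, then $\Delta\cap P$ contains a polycyclic group $\Lambda_0$ that acts cocompactly on the symmetric space of $G$. This group has no centralizer along which to bend. However, for \emph{every} $b\in P$, the groups $\Lambda_0$ and $b\Lambda_0b^{-1}$ together generate a polycyclic group, and this lets us adjoin $b$ to the holonomy by surgery. Finally, $\Delta$ and $P$ generate $G$.

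The realization problem is settled for compact groups by suspension, and for nilpotent groups by Haefliger \cite{H1}. Meigniez \cite{Me1}, \cite{Me2} used surgery along transversals to construct solvable Lie foliations whose holonomy is not polycyclic. That is the closest earlier construction, and the idea of adjoining an element to a polycyclic holonomy group in this way is his. Hector, Matsumoto and Meigniez \cite{HMM} used surgery to obtain nonhomogeneous $SL_2(\R)$-foliations from arithmetic data. In the direction of rigidity, Zimmer \cite{Z} proved that the holonomy is arithmetic when the leaves are symmetric spaces of noncompact type without factors of rank one. Meigniez and Nozawa \cite{MN} recently extended this to locally symmetric leaves without a Poincar\'e disk factor. Our results show that such theorems fail without a hypothesis on the leaves, and that no fixed degree of connectivity of the leaves is a substitute. We do not characterize all holonomy groups; the main theorem enlarges the given subgroup.

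Section \ref{prelim} contains the definitions and introduces the pieces, called blocks, from which the foliations are built. In Section \ref{surgerySec} we glue blocks along a graph. The arithmetic and solvable blocks are constructed in Section \ref{blocksSec}. The realization theorem is proved in Section \ref{mainSec} and extended to algebraic groups in Section \ref{algSec}.

Section \ref{exSec} gives examples. These include the exact realization of the elementary groups $E_n(R)$, non-arithmetic foliations with highly connected leaves, and foliations with arbitrarily prescribed singularities in their deformation spaces. We conclude with the basic Dirac operators of these foliations.

\section{Riemannian foliations and developing maps}\label{prelim}

\subsection{Basic definitions}

Manifolds are smooth and have no boundary unless stated otherwise. Let $G$ be a connected Lie group. A \textbf{Lie $G$-foliation} of a connected manifold $M$ is given by a homomorphism $h:\pi_1M\to G$ and an $h$-equivariant submersion $\widetilde M\to G$, whose fibers project to the leaves. Such a foliation is Riemannian. The group $\Gamma=h(\pi_1M)$ is its \textbf{holonomy group}, and we call $\Gamma$ \textbf{realizable} if $M$ can be chosen closed.

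Suppose that $M$ is closed. Then the leaves are dense if and only if $\Gamma$ is dense in $G$. In that case the Lie algebra $\g$ of $G$ is the structural algebra of the foliation, and the foliation determines $\Ad\Gamma$ up to an automorphism of $\g$ (see \cite[Chapter 4]{Mo}). Hence the countable set of \textbf{traces} $\tr\Ad\gamma$, $\gamma\in\Gamma$, is an invariant of the foliation.

In the rest of this section and the next, $G$ is the identity component of a real linear algebraic group, $K$ is a maximal compact subgroup, and $X=G/K$. Recall that $K$ is connected and $X$ is contractible.

\begin{definition}
An \textbf{$X$-foliation} of a connected manifold $W$ consists of a homomorphism $h:\pi_1W\to G$, the \textbf{holonomy}, and an $h$-equivariant submersion $D:\widetilde W\to X$, the \textbf{developing map}.
\end{definition}

Equivalently, one is given a flat $G$-bundle over $W$ and a section of the associated $X$-bundle that is transverse to the horizontal foliation. The fibers of $D$ define a Riemannian foliation of $W$. If $W$ is closed, then $D$ is a fiber bundle, because horizontal lifts for a bundle-like metric are complete.

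\begin{lemma}\label{frame}
Suppose that a closed manifold $M$ has an $X$-foliation with holonomy group $\Gamma$. Then a principal $K$-bundle $\widehat M$ over $M$ has a Lie $G$-foliation with holonomy group $\Gamma$. For every connected covering group $G_1\to G$, the same foliation realizes the full preimage of $\Gamma$ in $G_1$.
\end{lemma}

\begin{proof}
Let $\widehat M$ be the quotient of $\{(x,g)\in\widetilde M\times G: D(x)=gK\}$ by $\pi_1M$. The map $(x,g)\mapsto g$ is an equivariant submersion. On the universal cover of $\widehat M$ it lifts to $G_1$. The resulting holonomy group maps onto $\Gamma$. It contains the kernel of $G_1\to G$, since loops in a fiber $K$ represent all of $\pi_1G$.
\end{proof}

The next lemma is the Ehresmann--Thurston principle in our setting.

\begin{lemma}\label{open}
Let $G$ be semisimple, and let $(h,D)$ be an $X$-foliation of a closed manifold $M$. Every $h'\in\Hom(\pi_1M,G)$ close to $h$ is the holonomy of a nearby $X$-foliation $(h',D')$, which depends smoothly on $h'$.
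\end{lemma}

\begin{proof}
Choose $\chi\ge0$ in $C_c^\infty(\widetilde M)$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. Since $X$ is a Hadamard manifold, we may define $D'(x)$ as the barycenter of the points $h'(\gamma)h(\gamma)^{-1}D(x)$ with weights $\chi(\gamma^{-1}x)$. This map is $h'$-equivariant, depends smoothly on $h'$, and equals $D$ when $h'=h$. By compactness of $M$, it is a submersion when $h'$ is close to $h$.
\end{proof}

\subsection{Blocks}

\begin{definition}\label{block}
A \textbf{block} is a connected manifold $W$ with an $X$-foliation $(h,D)$ such that
\begin{enumerate}
\item $D$ is a fiber bundle with contractible fibers;
\item there is a smooth proper function $F:W\to[0,\infty)$ whose differential along the leaves vanishes nowhere on $\{F>0\}$.
\end{enumerate}
\end{definition}

When $W$ is compact we take $F=0$. By (1), a block is aspherical. By (2), for each $c>0$ the set $\{F\le c\}$ is a compact manifold with boundary and a deformation retract of $W$.

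\begin{lemma}\label{maps}
Let $(W_0,h_0,D_0)$ and $(W_1,h_1,D_1)$ be blocks. Suppose that a homomorphism $\varphi:\pi_1W_0\to\pi_1W_1$ and an element $g\in G$ satisfy $h_1\circ\varphi=gh_0g^{-1}$. Then there is a smooth $\varphi$-equivariant map $\widetilde f:\widetilde W_0\to\widetilde W_1$ with $D_1\circ\widetilde f=gD_0$.
\end{lemma}

\begin{proof}
The group $\pi_1W_0$ acts diagonally on $\{(x,y):D_1(y)=gD_0(x)\}$. The quotient is a fiber bundle over $W_0$ with contractible fibers, so it has a smooth section.
\end{proof}

\section{Surgery along transversals}\label{surgerySec}

Consider a finite connected graph with oriented edges and a chosen maximal tree. Suppose that we are given the following data.
\begin{itemize}
\item For each vertex $v$, a block $(W_v,h_v,D_v)$ with fundamental group $\pi_v$ and function $F_v$.
\item For each edge $e$, going from $v^-$ to $v^+$, a compact block $(W_e,h_e,D_e)$ with fundamental group $\pi_e$, homomorphisms $\varphi_e^\pm:\pi_e\to\pi_{v^\pm}$, and an element $g_e\in G$.
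\end{itemize}
We require that $g_e=1$ for the edges of the tree, and that
\begin{equation}\label{compat}
h_{v^-}\circ\varphi_e^-=h_e,\qquad h_{v^+}\circ\varphi_e^+=g_eh_eg_e^{-1}.
\end{equation}
Let $\pi$ be generated by the groups $\pi_v$ and letters $t_e$, subject to the relations
\[
t_e\,\varphi_e^-(\gamma)\,t_e^{-1}=\varphi_e^+(\gamma)\quad(\gamma\in\pi_e),\qquad t_e=1\ \text{ for $e$ in the tree}.
\]
By \eqref{compat}, the maps $h_v$ and the assignment $t_e\mapsto g_e$ define a homomorphism $h:\pi\to G$.

\begin{proposition}\label{glue}
There is a closed connected manifold $M$ with $\pi_1M=\pi$ that has an $X$-foliation with holonomy $h$. Its dimension may be any integer exceeding a bound that depends only on the largest dimension of a block. If all the $\varphi_e^\pm$ are injective and $j$ is given, then in sufficiently large dimension $\widetilde M$ is $j$-connected.
\end{proposition}

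\begin{proof}
Lemma \ref{maps} gives maps $f_e^\pm:W_e\to W_{v^\pm}$ whose lifts pull the developing maps back to $D_e$ and to $g_eD_e$, respectively. Choose $c>0$ such that the images of these maps lie in the sets $\{F_v<c\}$.

We first replace the vertex blocks by closed manifolds. For $d$ large, embed each $W_v$ in $\R^d$ and let $\nu_v$ be its normal bundle. The total space of $\nu_v$ is parallelizable and carries the pullback $X$-foliation. Put
\[
M_v=\{(x,w)\in\nu_v: F_v(x)+|w|^2=c\}.
\]
The differential of $F_v+|w|^2$ along the leaves is nonzero at each point of $M_v$. This is clear if $w\ne0$, and it follows from Definition \ref{block}(2) if $w=0$. Therefore $M_v$ is a closed, stably parallelizable manifold of dimension $d-1$, on which the developing map restricts to a submersion.

The set $\{F_v+|w|^2\le c\}$ has the homotopy type of $W_v$. After removal of the submanifold $\{w=0,\ F_v<c\}$, which has codimension $d-\dim W_v$, it retracts radially onto $M_v$. By general position, the projection $M_v\to W_v$ is therefore as highly connected as we wish when $d$ is large.

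Over $\{F_v<c\}$, the manifold $M_v$ is a sphere bundle. Assume that the dimension of the spheres exceeds $2\dim W_e$ for all $e$. Then the maps $f_e^\pm$ lift to the manifolds $M_{v^\pm}$. After a generic perturbation \emph{along the spheres}, the lifts are pairwise disjoint embeddings. They still pull the developing maps back to $D_e$ and $g_eD_e$, so they are transverse to the foliations.

The normal bundles of the two embeddings of $W_e$ are both stably inverse to $TW_e$, and their common rank exceeds $\dim W_e$. Hence they are isomorphic to one Euclidean vector bundle $\eta_e\to W_e$. By transversality, we may represent each normal bundle by a subbundle of the tangent bundle to the leaves. The leafwise exponential map then gives pairwise disjoint tubular neighborhoods $\eta_e\hookrightarrow M_{v^\pm}$ whose fibers lie in leaves. On the two copies of $\eta_e$, the developing maps are the pullbacks of $D_e$ and $g_eD_e$.

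For each $e$, delete the zero sections from these two copies and identify $w$ in one with $w/|w|^2$ in the other. The result is a closed connected manifold $M$. On each of the two copies, the flat $G$-bundle and its section are isomorphic to the pullback of those on $W_e$. The identification commutes with the projection to $W_e$, so these data glue and define an $X$-foliation of $M$. Since all the codimensions are at least three, van Kampen's theorem gives $\pi_1M=\pi$. The holonomy is $h_v$ on $\pi_v$, and it is $g_e$ on $t_e$ because the developing maps on the two sides differ by $g_e$.

Finally, $M$ is a graph of spaces. Its vertex spaces are the complements of the tubes in the $M_v$, and its edge spaces are the sphere bundles of the $\eta_e$. For $d$ large, these map to $W_v$ and $W_e$ by $(j+1)$-connected maps. Thus $M$ has a $(j+1)$-connected map to the graph of spaces formed by the blocks and the maps $f_e^\pm$. That space is aspherical when the $\varphi_e^\pm$ are injective.
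\end{proof}

\section{Arithmetic and solvable blocks}\label{blocksSec}

In this section $G$ is a connected semisimple Lie group with trivial center and real rank $r\ge1$.

\subsection{Integral structure}\label{integral}

By the restricted root decomposition, $\g$ has a basis $e_1,\dots,e_n$ with
\begin{equation}\label{basis}
[e_i,e_j]=n_{ij}e_j\qquad(1\le i\le r,\ 1\le j\le n).
\end{equation}
Here $e_1,\dots,e_r$ are dual to the simple roots, and for each $j$ the integers $n_{1j},\dots,n_{rj}$ are all nonnegative or all nonpositive. The Lie algebra $\g$ has a rational form \cite{B1}. With respect to it, the conditions that $(e_j)$ be a basis satisfying \eqref{basis} define a nonempty semialgebraic set over $\Q$, which has a point with real algebraic coordinates. We may therefore assume that the structure constants of $(e_j)$ lie in a number field $k\subset\R$. Enlarging $k$ if necessary, we assume that
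\[
k\neq\Q .
\]
Let $\OO$ be the ring of integers of $k$.

Let $\mathfrak a$ be the span of $e_1,\dots,e_r$, and let $\n$ and $\n^-$ be spanned by the $e_j$ with $\sum_in_{ij}$ positive and negative, respectively. Denote the corresponding connected groups by $A$, $N$, $N^-$, and let $P=Z_G(A)N$ be the minimal parabolic subgroup. We use three standard facts: $NA$ acts simply transitively on $X$; the group $P$ normalizes $N$ and $NA$ and acts trivially on $NA/N$; and $N^-P$ is open in $G$.

A suitable integer multiple of $\sum_j\OO e_j$ is a Lie ring $\g_\OO$. It is a lattice in the real semisimple Lie algebra
\[
\h=\g_\OO\otimes_\Z\R=\g\oplus\g',
\]
where $\g'$ corresponds to the archimedean places of $k$ other than the given one. Since $k\ne\Q$, there is such a place, and so
\begin{equation}\label{inj}
\text{every nonzero element of $\g_\OO$ has a nonzero component in $\g'$.}
\end{equation}
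Let $H=G\times G'$ be the identity component of $\operatorname{Aut}\h$, and let $\Delta_0\subset H$ be the stabilizer of $\g_\OO$. Projection to $G$ identifies $\Delta_0$ with a subgroup of finite index in the group of $\OO$-linear automorphisms of $\g_\OO$. We regard $\Delta_0$ also as a subgroup of $G$.

Fix a torsion-free normal subgroup $\Delta$ of finite index in $\Delta_0$. By Dirichlet's theorem, $\OO$ has a unit $u>1$. Replacing $u$ by a power, we may assume that the automorphisms
\[
a_i=\exp\bigl((\log u)\,e_i\bigr):\ e_j\mapsto u^{n_{ij}}e_j
\]
lie in $\Delta$. They generate a lattice $\Lambda_A$ in $A$. For a sufficiently divisible integer $m\ge1$, we also have
\begin{equation}\label{unip}
\exp(xe_j)\in\Delta\qquad\text{for all }x\in m\OO\text{ and }e_j\in\n\cup\n^- .
\end{equation}
Let $\Lambda_0\subset\Delta\cap NA$ be generated by $\Lambda_A$ and the elements $\exp(me_j)$ with $e_j\in\n$.

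\begin{lemma}\label{generate}
The subgroups $\Delta$ and $P$ generate $G$ as an abstract group. If $G$ has no compact factors, then $\Delta$ is dense in $G$.
\end{lemma}

\begin{proof}
For $e_j\in\n^-$, the $A$-conjugates of $\exp(me_j)$ are all the elements $\exp(te_j)$ with $t>0$. Hence the group generated by $\Delta$ and $P$ contains the open set $N^-P$, and it equals $G$. Since $m\OO$ is dense in $\R$, the closure of $\Delta$ contains $N$ and $N^-$ by \eqref{unip}. These generate $G$ if there are no compact factors.
\end{proof}

\subsection{The arithmetic block}

Let $X'=G'/K'$ be the symmetric space of $G'$. The manifold $W_\Delta=\Delta\backslash(X\times X')$ has an $X$-foliation whose developing map is the first projection and whose holonomy is the inclusion of $\Delta$ in $G$. The following proof adapts the short vector argument of Kazhdan and Margulis \cite{KM}; compare Raghunathan's exhaustion function \cite{R1}. The point for us is that short vectors can be moved using the second factor alone.

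\begin{proposition}\label{arith}
The manifold $W_\Delta$ is a block.
\end{proposition}

\begin{proof}
Only condition (2) of Definition \ref{block} needs proof. Give $\h$ the inner product defined by the Killing form and the Cartan involution of $K\times K'$. Choose $\varepsilon>0$ such that $|w|^2<\varepsilon$ implies $\|\ad w\|<1/\dim\h$. Choose a smooth function $\phi$ on $(0,\infty)$ that vanishes on $[\varepsilon,\infty)$, has $\phi'<0$ on $(0,\varepsilon)$, and tends to $\infty$ at $0$. For $y\in H$, put
\[
F(y)=\sum_{0\neq v\in\g_\OO}\phi\bigl(|y^{-1}v|^2\bigr).
\]
The sum is locally finite. It is left invariant under $\Delta_0$ and right invariant under $K\times K'$, so it defines a smooth function on $W_\Delta$.

We check that $F$ is proper. Suppose that $F(y_l)$ is bounded. The lattices $y_l^{-1}\g_\OO$ have constant covolume, and their nonzero vectors are bounded away from $0$. By Mahler's criterion, after passing to a subsequence they have bases that converge to a basis of a lattice $L$. The structure constants in these bases are convergent integers, so they are eventually constant. Hence $y_l^{-1}\g_\OO=\alpha_lL$ for automorphisms $\alpha_l$ of $\h$ tending to $1$, and $\alpha_l\in H$ for $l\ge l_0$. It follows that $\Delta_0y_l=\Delta_0y_{l_0}\alpha_{l_0}\alpha_l^{-1}$ converges in $\Delta_0\backslash H$. Since $\Delta$ has finite index in $\Delta_0$, this proves properness.

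Now suppose that $F(y)>0$. The set $S$ of nonzero $w\in y^{-1}\g_\OO$ with $|w|^2<\varepsilon$ is then nonempty. Any product of operators $\ad w$ with $w\in S$ preserves the lattice $y^{-1}\g_\OO$, so its trace is an integer. By the choice of $\varepsilon$, this trace has absolute value less than $1$, so it is zero. Consequently the associative algebra generated by these operators consists of nilpotent endomorphisms.

The components $w'\in\g'$ of the elements $w\in S$ therefore generate a subalgebra of $\ad$-nilpotent elements. Such a subalgebra lies in the nilradical of a minimal parabolic subalgebra of $\g'$ (see \cite{BT}). The group $K'$ acts transitively on minimal parabolic subalgebras. Hence there is an Iwasawa decomposition $\g'=\mathfrak k'\oplus\mathfrak a'\oplus\n'$, compatible with our Cartan involution, such that $w'\in\n'$ for all $w\in S$.

Choose $Y\in\mathfrak a'$ in the open positive chamber. The operator $\ad Y$ is symmetric, zero on $\g$, and positive definite on $\n'$. By \eqref{inj}, each $w'$ is nonzero. Thus
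\[
\frac{d}{dt}\Big|_{t=0}F\bigl(y\exp tY\bigr)=-2\sum_{w\in S}\phi'\bigl(|w|^2\bigr)\,\bigl\langle[Y,w'],w'\bigr\rangle>0 .
\]
Since $Y\in\g'$, the curve $y\exp tY$ projects into a leaf.
\end{proof}

\subsection{Solvable blocks}

For a set $\Sigma$, let $\Map(\Sigma,N)$ be the nilpotent group of all maps from $\Sigma$ to $N$. The group $\Lambda_A$ acts on it by pointwise conjugation.

\begin{lemma}\label{poly}
Let $\Lambda$ be a finitely generated subgroup of $\Map(\Sigma,N)\rtimes\Lambda_A$ that contains $\Lambda_A$. Then $\Lambda=\Lambda_N\rtimes\Lambda_A$, where $\Lambda_N$ is finitely generated, torsion-free and nilpotent.
\end{lemma}

\begin{proof}
The group $\Lambda_N=\Lambda\cap\Map(\Sigma,N)$ is generated by the $\Lambda_A$-conjugates of finitely many elements $\exp x$, with $x\in\Map(\Sigma,\n)$. Let $y_1,\dots,y_p$ be all the components of these elements $x$ with respect to the basis $(e_j)$, so that each $y_i$ is a real function on $\Sigma$ times a basis vector. Let $q$ be a common denominator for the coefficients of the Campbell--Hausdorff formula of $\n$. Let $\mathcal L$ be the $\OO$-module spanned by the elements
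\[
q^{1-l}\,[y_{i_1},[y_{i_2},\dots,y_{i_l}]\cdots],\qquad l\ge1 .
\]
Only finitely many of these are nonzero, so $\mathcal L$ is a free abelian group of finite rank. The group $\Lambda_A$ multiplies each of them by powers of the unit $u$, so it preserves $\mathcal L$. Since $[\mathcal L,\mathcal L]\subset q\mathcal L$, the set $\exp\mathcal L$ is a group, and it contains $\Lambda_N$. It is a discrete subgroup of the simply connected nilpotent Lie group with Lie algebra $\mathcal L\otimes_\Z\R$. Hence all of its subgroups are finitely generated \cite[Chapter II]{R2}.
\end{proof}

The holonomy in the next proposition need not be injective.

\begin{proposition}\label{solv}
Let $\Lambda=\Lambda_N\rtimes\Lambda_A$, where $\Lambda_N$ is finitely generated, torsion-free and nilpotent, and $\Lambda_A$ is any lattice in $A$. Let $h:\Lambda\to NA$ be a homomorphism that is the identity on $\Lambda_A$ and maps $\Lambda_N$ into $N$. If $\log h(\Lambda_N)$ spans $\n$, then there is a compact block with fundamental group $\Lambda$ and holonomy $h$. Its dimension depends only on $\Lambda$.
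\end{proposition}

\begin{proof}
Let $\widehat N$ be the real Malcev completion of $\Lambda_N$. The action of $\Lambda_A$ on $\Lambda_N$ extends uniquely to $\widehat N$, and $h$ extends uniquely to a homomorphism $p:\widehat N\to N$ \cite[Chapter II]{R2}. By uniqueness $p$ is $\Lambda_A$-equivariant, and by hypothesis it is onto. The formula
\[
(\lambda a)\cdot(x,a')=(\lambda\,a(x),\,aa')\qquad(\lambda\in\Lambda_N,\ a\in\Lambda_A)
\]
defines a free, proper and cocompact action of $\Lambda$ on the contractible manifold $\widehat N\times A$. The map $D(x,a')=p(x)a'K$ is $h$-equivariant. Since $NA$ acts simply transitively on $X$, it is a fiber bundle with contractible fiber $\ker p$.
\end{proof}

In particular, $\Lambda_0$ is the fundamental group of a compact block $W_0$ whose holonomy is the inclusion of $\Lambda_0$ in $G$.

\section{The realization theorem}\label{mainSec}

We first give the precise form of the construction, with the notation of Section \ref{blocksSec}.

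\begin{theorem}\label{exact}
Let $\Delta_1$ be a subgroup of finite index in $\Delta_0$, and let $b=(b_1,\dots,b_s)$ be any finite sequence of elements of $P$. There is a closed manifold $M$ with an $X$-foliation whose holonomy group is
\[
\Gamma_b=\langle\Delta_1,b_1,\dots,b_s\rangle .
\]
The dimension of $M$ may be chosen independently of $s$ and $b$. Moreover, the foliation belongs to a smooth family of $X$-foliations of $M$, parametrized by the points $b'$ near $b$ in $P^s$, with holonomy groups $\Gamma_{b'}$.
\end{theorem}

\begin{proof}
We may choose the group $\Delta$ inside $\Delta_1$. Let $\delta_1,\dots,\delta_l$ represent the cosets in $\Delta_1/\Delta$.

Regard $\Lambda_0$ as a group of constant maps in $\Map(P,P)$, and let $\beta\in\Map(P,P)$ be the identity map of $P$. Put
\[
\Lambda=\langle\Lambda_0,\ \beta\Lambda_0\beta^{-1}\rangle .
\]
Because $P$ acts trivially on $NA/N$, this group is contained in $\Map(P,N)\rtimes\Lambda_A$. Thus Lemma \ref{poly} applies to it. For each $i$, evaluation at $b_i$ is a homomorphism from $\Lambda$ onto $\langle\Lambda_0,b_i\Lambda_0b_i^{-1}\rangle$ that satisfies the hypotheses of Proposition \ref{solv}. Let $W_i$ be the resulting compact block.

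Form a graph with the vertex blocks $W_\Delta,W_1,\dots,W_s$. Every edge block is $W_0$, and every $\varphi^-_e$ is the inclusion of $\Lambda_0$. The edges are the following.
\begin{enumerate}
\item For each $i$, an edge from $W_\Delta$ to $W_i$, with $\varphi_e^+$ the inclusion and $g_e=1$. These edges form the maximal tree.
\item For each $i$, a loop at $W_i$, with $\varphi_e^+(\lambda)=\beta\lambda\beta^{-1}$ and $g_e=b_i$.
\item For each $\delta_j$, a loop at $W_\Delta$, with $\varphi_e^+(\lambda)=\delta_j\lambda\delta_j^{-1}$ and $g_e=\delta_j$. Here $\varphi_e^+$ takes values in $\Delta$ because $\Delta$ is normal.
\end{enumerate}
The conditions \eqref{compat} hold, and the image of the resulting homomorphism $h_b:\pi\to G$ is $\Gamma_b$. Proposition \ref{glue} provides $M$. The dimensions of the blocks do not depend on $s$ or $b$.

For fixed $s$, the group $\pi$ does not depend on $b$, and $h_{b'}$ is defined for all $b'\in P^s$ and depends smoothly on $b'$. The last assertion follows from Lemma \ref{open}.
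\end{proof}

\begin{theorem}\label{main}
\emph{(Realization Theorem)} Let $G$ be a connected semisimple Lie group. There is an integer $d(G)$ such that every finitely generated subgroup of $G$ is contained in the holonomy group of a Lie $G$-foliation with dense leaves on a closed manifold of dimension $d(G)$.
\end{theorem}

\begin{proof}
By Lemma \ref{frame}, it suffices to find $X$-foliations for the adjoint group, so assume that $G$ has trivial center. A connected Lie group has a finitely generated dense subgroup. We may therefore assume that the given subgroup is dense, with generators $g_1,\dots,g_l$.

If $G$ is compact, then $X$ is a point, and we take a surface of genus $l$ with a homomorphism from its fundamental group onto $\langle g_1,\dots,g_l\rangle$. Otherwise, by Lemma \ref{generate}, each $g_i$ is a word in elements of $\Delta_0$ and of $P$. Let $b_1,\dots,b_s$ be the elements of $P$ that occur in these words. Theorem \ref{exact}, with $\Delta_1=\Delta_0$, gives a holonomy group that contains every $g_i$.
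\end{proof}

\begin{corollary}\label{deform}
Let $G$ be a nontrivial connected semisimple Lie group with trivial center and no compact factors, and let $s\ge1$. There is a closed manifold with a smooth family of Lie $G$-foliations $\mathcal F_\tau$ with dense leaves, defined for $\tau$ near $0$ in $\R^s$, with the following properties.
\begin{enumerate}
\item The holonomy group of $\mathcal F_0$ is the arithmetic group $\Delta_0$.
\item For almost every $\tau$, the traces of $\mathcal F_\tau$ include $s$ algebraically independent numbers.
\item Uncountably many of the $\mathcal F_\tau$ are pairwise nondiffeomorphic.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{exact} with $\Delta_1=\Delta_0$, $b_i=1$ and $b_i'=\exp(\tau_ie_1)$, and pass to the $K$-bundles of Lemma \ref{frame}. These bundles are isomorphic for small $\tau$. The leaves are dense by Lemma \ref{generate}. The trace $\tr\Ad b_i'=\sum_je^{n_{1j}\tau_i}$ is a nonconstant Laurent polynomial in $e^{\tau_i}$ with integer coefficients, which gives (2). These traces take uncountably many values, while each foliation has only countably many traces. This gives (3).
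\end{proof}

\section{The realization theorem for algebraic groups}\label{algSec}

\begin{theorem}\label{algebraic}
The conclusion of Theorem \ref{main} holds for every connected Lie group whose Lie algebra is that of a real linear algebraic group. In particular, it holds whenever $\g=[\g,\g]$.
\end{theorem}

\begin{proof}
The last assertion follows from the first by the theorems of Ado and Chevalley, since the derived algebra of a linear Lie algebra is algebraic.

The conclusion passes from a group to its quotients, by composition of the developing map with the quotient map. By Lemma \ref{frame}, it is enough to construct $X$-foliations for $G=\mathbf G(\R)^\circ$, where $\mathbf G=\mathbf L\ltimes\mathbf U$ with $\mathbf L$ connected reductive and $\mathbf U$ unipotent. We may replace $\mathbf U$ by the free nilpotent group of the same class on the $\mathbf L$-module $\operatorname{Lie}\mathbf U$, since this group maps equivariantly onto $\mathbf U$. Now $\mathbf G$ is determined by a real reductive group and one of its representations, and such data descend to the field of real algebraic numbers. So we may assume that $\mathbf G$ is defined over a number field $k\subset\R$ with $k\ne\Q$, and that a maximal $\R$-split torus $\mathbf A$ is defined and split over $k$.

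Let $\mathbf P\supset\mathbf A$ be a minimal parabolic $k$-subgroup of $\mathbf G$; it contains $\mathbf U$. Put $P=\mathbf P(\R)\cap G$ and $A=\mathbf A(\R)^\circ$. Let $N$ be the unipotent radical of $P$, and let $N^-$ be the unipotent radical of the opposite parabolic subgroup of the Levi factor. The three standard facts of Section \ref{integral} remain true.

Let $\Delta\subset\mathbf G(k)\cap G$ be a torsion-free arithmetic subgroup. Choose $k$-bases of $\n$ and $\n^-$ that consist of weight vectors for $\mathbf A$. As before, $\Delta$ contains a lattice $\Lambda_A\subset A$, formed by values of cocharacters at powers of a unit, and it satisfies \eqref{unip}. The proofs that $\Delta$ and $P$ generate $G$, and of Lemma \ref{poly} and Proposition \ref{solv}, are unchanged. So are the realization arguments of Section \ref{mainSec}, with $\Delta_1=\Delta$. It remains only to find a block with holonomy $\Delta\subset G$, for some such $\Delta$.

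Let $H$ be the identity component of the subgroup of $\mathbf G(k\otimes_\Q\R)$ on which the norm of every $k$-character of $\mathbf G$ has absolute value one. After passing to a subgroup of finite index, we have $\Delta\subset H$. Since $k$ has a second archimedean place, the projection $H\to G$ is onto. Choose a maximal compact subgroup $K_H\subset H$ that projects into $K$. Then $D:H/K_H\to X$ is a fiber bundle with contractible total space and base, so its fibers are contractible. This is condition (1) of Definition \ref{block} for $W=\Delta\backslash H/K_H$.

Let $\overline H$ be the adjoint group of the quotient of $\operatorname{Lie}H$ by its radical. The group $\Delta$ maps onto an arithmetic subgroup $\overline\Delta$ of $\overline H$, and it meets the kernel of $H\to\overline H$ in a cocompact subgroup (see \cite{B2}). The latter holds because the norm condition makes the central torus anisotropic over $\Q$. Hence $\Delta\backslash H\to\overline\Delta\backslash\overline H$ is proper. Shrinking $\Delta$ if necessary, we may pull back the function $F$ of Proposition \ref{arith}, formed with the image of $K_H$, to a proper function on $W$. (If $\overline H$ is trivial, take $F=0$.) The vector $Y$ in the proof of that proposition lifts to the derived algebra of the Levi factor at the other places of $k$. This lift projects to zero in $\g$, so it is tangent to the leaves of $W$. Condition (2) follows.
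\end{proof}

\section{Examples}\label{exSec}

Throughout this section $k=\Q(\sqrt2)$ and $\OO=\Z[\sqrt2]$.

\subsection{Linear groups over finitely generated rings}

For a subring $R\subset\R$, let $E_n(R)\subset SL_n(\R)$ be generated by the elementary matrices with entries in $R$.

\begin{theorem}
Let $n\ge3$, and let $R\subset\R$ be a finitely generated ring containing $\sqrt2$. Then $E_n(R)$ is the holonomy group of a Lie $SL_n(\R)$-foliation with dense leaves on a closed manifold. In particular, this holds for $SL_n(\OO[t_1,\dots,t_m])$ whenever $t_1,\dots,t_m\in\R$ are algebraically independent.
\end{theorem}

\begin{proof}
Since $\OO$ is Euclidean, $E_n(\OO)=SL_n(\OO)$. By the commutator relations for elementary matrices, $E_n(R)$ is generated by $SL_n(\OO)$ and the upper triangular matrices $1+r_iE_{12}$, where the $r_i$ generate the ring $R$. Apply Theorem \ref{exact}, with $\g_\OO=\mathfrak{sl}_n(\OO)$ and $\Delta_1$ the image of $SL_n(\OO)$ in the adjoint group. The group $E_n(R)$ contains the center of $SL_n(\R)$, so Lemma \ref{frame} realizes it exactly. Finally, Suslin's theorem \cite{Su} states that $SL_n=E_n$ over $\OO[t_1,\dots,t_m]$ for $n\ge3$.
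\end{proof}

\subsection{Highly connected leaves}\label{leaves}

In this subsection and the next, $G=PSL_2(\R)$ and $X$ is the upper half plane, so that an $X$-foliation is a transversely hyperbolic foliation of codimension two. Let $\Delta\subset G$ be the image of the principal congruence subgroup of level $3$ in $SL_2(\OO)$. It is torsion-free and dense, and $W_\Delta$ is a Hilbert modular surface. The stabilizer of $\infty$ in $\Delta$ is
\[
\Delta_\infty=3\OO\rtimes\langle a\rangle,\qquad a(z)=uz,
\]
where $3\OO$ acts by translations and $u>1$ is a unit. For a finitely generated torsion-free $\OO$-module $L$, write $\Lambda(L)=L\rtimes\langle a\rangle$, with $a$ acting as multiplication by $u$.

\begin{example}
Let $t\in\R$ be transcendental, and let $\Lambda=\Lambda(3\OO+t\OO)\subset G$. Proposition \ref{solv} provides compact blocks for $\Delta_\infty$ and $\Lambda$. Applying Proposition \ref{glue} to a single edge, we obtain a closed manifold $M$ with
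\[
\pi_1M=\Delta*_{\Delta_\infty}\Lambda ,
\]
and we may assume that $\widetilde M$ is $j$-connected for any given $j$.

Nagao's theorem \cite[II.1.6]{Se} states that $SL_2(k[t])=SL_2(k)*_{B(k)}B(k[t])$, where $B$ is the upper triangular subgroup. Modulo the center, both $\Delta$ and $\Lambda$ meet $B(k)$ exactly in $\Delta_\infty$. By the normal form theorem for amalgams, the holonomy $\pi_1M\to G$ is injective. Hence the leaves of the Lie foliation of $\widehat M$ are the fibers of $D:\widetilde M\to X$, and these are homotopy equivalent to $\widetilde M$.

We have obtained a Lie $PSL_2(\R)$-foliation with dense, $j$-connected leaves and finitely presented holonomy group. It is not arithmetic, because this group contains
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\3&1\end{smallmatrix}\right)$, a matrix of trace $2+3t$.
\end{example}

\subsection{Deformation spaces}

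The next theorem shows that the deformations of these foliations can be arbitrarily singular. Encoding polynomial equations by elementary relations is a standard device; for representation varieties see Kapovich and Millson \cite{KaM}.

\begin{theorem}
Let $Z\subset\R^n$ be the zero set of a family of polynomials with integer coefficients, and let $\xi\in Z$. There is a closed manifold $M$ with a transversely hyperbolic foliation of codimension two, with dense leaves and holonomy $h$, such that the germ of $\Hom(\pi_1M,G)$ at $h$ is analytically isomorphic to the germ of $G\times Z$ at $(1,\xi)$. The first factor corresponds to conjugation, and every representation near $h$ is the holonomy of a nearby foliation.
\end{theorem}

\begin{proof}
By introducing further coordinates, we may assume that $Z$ is defined in variables $x_0,\dots,x_n$ by the equation $x_0=1$, homogeneous linear equations with integer coefficients, and finitely many equations
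\begin{equation}\label{quad}
x_ix_j=x_l\qquad\text{with }\xi_i>0 .
\end{equation}
Positivity is arranged by adding an integer multiple of $x_0$ to the first factor of each product.

Let $L$ be the $\OO$-module generated by symbols $f_0,\dots,f_n$ subject to the linear equations, modulo torsion. For a solution $x$ of the linear equations, let $\Lambda(L)$ act on $X$ as follows: $a(z)=uz$, and $\sum y_if_i$ acts as translation by $3\sum y_ix_i$.

Form a graph with the two vertex groups $\Delta$ and $\Lambda(L)$. Join them by an edge with group $\Lambda(\OO)$, which is mapped onto $\Delta_\infty$ by $y\mapsto 3y$ and into $\Lambda(L)$ by $y\mapsto yf_0$. For each equation \eqref{quad}, attach a loop $e$ at $\Lambda(L)$ with group $\Lambda(\OO^2)$ and
\[
\varphi_e^-(y,y')=yf_0+y'f_j,\qquad\varphi_e^+(y,y')=yf_i+y'f_l,\qquad g_e(z)=x_iz .
\]
All the edge maps send $a$ to $a$.

For $x\in Z$ near $\xi$, these data define a homomorphism $h_x:\pi\to G$. For $x=\xi$, Propositions \ref{arith} and \ref{solv} provide blocks for all the vertices and edges, satisfying \eqref{compat}. Proposition \ref{glue} then gives $M$, with $\pi_1M=\pi$ and holonomy $h=h_\xi$. The leaves are dense because $\Delta$ is dense.

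Now let $\rho\in\Hom(\pi,G)$ be close to $h$. Since $\Delta$ is an irreducible lattice in a semisimple group of real rank two, Margulis's vanishing theorem gives $H^1(\Delta,\g)=0$ \cite[Chapter IX]{Mar}. Also, $\Delta$ has trivial centralizer in $G$. By Weil's local rigidity theorem \cite[Chapter VI]{R2}, there is a unique $g$ near $1$, depending analytically on $\rho$, such that $g^{-1}\rho g$ is the inclusion on $\Delta$. Replace $\rho$ by this conjugate.

The group $\rho(L)$ commutes with the translation $\rho(f_0):z\mapsto z+3$. It therefore consists of translations, given by an additive map $\eta:L\to\R$. The relation with $a$ gives $\eta(u\,\cdot)=u\,\eta(\cdot)$. Since $\Q(u)=k$, the map $\eta$ is $\OO$-linear. Thus $x_i=\eta(f_i)/3$ solves the linear equations, and $x_0=1$.

For each loop $e$, the element $\rho(t_e)$ commutes with $a$, so it is a dilation $z\mapsto\lambda z$. The remaining relations of the loop say that $\lambda x_0=x_i$ and $\lambda x_j=x_l$. Hence $x\in Z$ and $\rho=h_x$. We have constructed an analytic local inverse to the map $(g,x)\mapsto gh_xg^{-1}$. The last assertion follows from Lemma \ref{open}.
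\end{proof}

\subsection{Basic Dirac operators}

Let $G$ be as in Section \ref{blocksSec}. Suppose that it acts properly, cocompactly and isometrically on a connected Riemannian manifold $T$, and let $E\to T$ be an equivariant graded Clifford bundle with an invariant Clifford connection. By Abels' slice theorem \cite{Ab}, $T=G\times_KT_0$ for a closed $K$-manifold $T_0$.

Take any of the $X$-foliations of Theorem \ref{exact} with dense holonomy group $\Gamma_b$. The closed manifold $\widehat M\times_KT_0$ has a Riemannian foliation that develops into $T$ by $[x,g,y]\mapsto gy$. The fibers of this map are those of $D$, so they are connected. The basic sections of the induced foliated bundle are therefore the $\Gamma_b$-invariant sections of $E$, and by density these are the $G$-invariant sections. On them, the transversal Dirac operator is the restriction of the Dirac operator of $T$.

These foliations play the role, for noncompact $G$, of the suspensions studied in \cite{BKR}. Their basic index is independent of $b$, although their holonomy groups range from arithmetic groups to groups with any number of algebraically independent traces.

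\end{document}
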